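# Helly-type theorems from Betti numbers: the Kalai–Meshulam conjectures and linear Helly bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kalai and Meshulam conjectured that the fractional Helly theorem holds for families of sets in $\mathbb R^d$ whose intersections have polynomially growing Betti numbers. We prove this for arbitrary sets, assuming only that intersections of at most $d$ sets have bounded Betti numbers. We disprove their companion conjecture for abstract simplicial complexes in every degree $d\ge1$. We also show that Helly and Radon numbers are at most linear in the Betti numbers of the intersections, where the previous general bounds came from iterated Ramsey theorems. Finally, we prove the fractional Helly theorem and the second selection lemma for continuous maps, answering two questions of Holmsen and Hubard.

## 1. Introduction

Tancer [T] proved that the barycentric subdivision of the $k$-skeleton of the $(2k+2)$-simplex is not the nerve of a family of convex sets in $\mathbb R^{2k}$. His proof uses convexity only to map a complex into the sets, with control over where each face goes. The van Kampen–Flores theorem does the rest.

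This raises a general question. Which restrictions on intersection patterns come from the dimension of the ambient space, and how complicated may the sets be before these restrictions disappear? We settle several open forms of this question.

**Conventions.** Homology is singular homology over a fixed field $\mathbb F$. For $j\ge0$, let $\beta_j(A)$ be the $j$th reduced Betti number, with $\beta_j(\emptyset)=0$. Sets need not be open or closed, and families may have repeated members.

A *space of dimension at most $d$* is a Hausdorff space whose compact subsets have covering dimension at most $d$. Examples are $\mathbb R^d$, $d$-manifolds and $d$-dimensional simplicial complexes. Throughout, $d\ge1$. We write $\Delta_M^{(k)}$ for the $k$-skeleton of the $M$-simplex.

### 1.1. The Kalai–Meshulam conjectures

The fractional Helly theorem [KL] concerns $n$ convex sets in $\mathbb R^d$. If at least $\alpha\binom n{d+1}$ of their $(d+1)$-tuples intersect, then some point lies in at least $cn$ of the sets, where $c=c(\alpha,d)>0$. The optimal value is $c=1-(1-\alpha)^{1/(d+1)}$ [K1], and the theorem extends to good covers [AKMM].

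In 2004 Kalai and Meshulam [K2] proposed that polynomial growth of Betti numbers should suffice, as part of a theory of "homological VC-dimension". We follow the formulations in [BK, §2.5] and [ABG, Conjecture 1].

**Geometric conjecture.** Let $\Psi$ grow polynomially. Suppose that every intersection of at most $m$ members of a family of sets in $\mathbb R^d$ has Betti numbers at most $\Psi(m)$. Then the family satisfies the fractional Helly theorem for $(d+1)$-tuples, with $c$ depending only on $\alpha$, $d$ and $\Psi$.

The growth allowed is $O(m^d)$ in [ABG] and $O(m^{d+1})$ in [BK].

**Abstract conjecture.** Let $K$ be a simplicial complex on $n$ vertices. Suppose that, for every $m\ge1$, each induced subcomplex on $m$ vertices has total reduced Betti number at most $Cm^d$. If $K$ has at least $\alpha\binom n{d+1}$ faces of dimension $d$, then it has a face with at least $cn$ vertices, where $c=c(\alpha,d,C)>0$.

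Goaoc, Holmsen and Patáková [GHP], building on [HL] and [Pv], proved the geometric conjecture for bounded $\Psi$. Avvakumov, Bin and Goaoc [ABG] extended this to functions $\Psi$ that diverge sufficiently slowly. Those results need only the first $\lceil d/2\rceil$ Betti numbers, but they need tight control of intersections of many sets. We prove the conjecture with no growth condition.

**Theorem A.** *Let $Y$ be a space of dimension at most $d$ with $\beta_d(Y)\le b$, for example $Y=\mathbb R^d$. Let $\mathcal F$ be a family of $n\ge d+1$ subsets of $Y$ such that*
$$\beta_{d-j}(A_1\cap\dots\cap A_j)\le b$$
*for $1\le j\le d$ and all $A_1,\dots,A_j\in\mathcal F$, not necessarily distinct. If at least $\alpha\binom n{d+1}$ of the $(d+1)$-element subfamilies intersect, then some point lies in at least*
$$\frac{\alpha\, n}{2(d+1)(b+1)}$$
*members of $\mathcal F$.*

Taking $b=\Psi(d)$ proves the geometric conjecture for every function $\Psi$. Hyperplanes in general position show that $(d+1)$-tuples cannot be replaced by $d$-tuples.

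The abstract conjecture fails, even for arbitrarily slow growth.

**Theorem B.** *Let $\Psi\colon\mathbb N\to[0,\infty)$ be nondecreasing and unbounded, let $q\in\mathbb N$, and let $\varepsilon>0$. There is a simplicial complex $K$ on $n\ge q$ vertices such that:*

1. *every induced subcomplex on $m\ge1$ vertices has total reduced Betti number at most $\Psi(m)$, over every field;*
2. *every set of at most $q$ vertices is a face;*
3. *every face has at most $\varepsilon n$ vertices.*

Taking $\Psi(m)=Cm^d$ and $q=d+1$ disproves the abstract conjecture for all $d\ge1$ and $C>0$, already for $\alpha=1$.

### 1.2. Helly and Radon numbers

Goaoc, Paták, Patáková, Tancer and Wagner [GPPTW], extending Matoušek [Ma], bounded the Helly number of a family in $\mathbb R^d$ whose intersections have their first $\lceil d/2\rceil$ Betti numbers at most $b$. Patáková [Pv] did the same for the Radon number. These proofs iterate Ramsey's theorem and give enormous bounds.

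Paták [Pk] obtained a polynomial bound, $O(b^{2d+3})$, when only $\beta_0$ among these Betti numbers may be nonzero. Extending his approach to the general case was open [PP]. We obtain a linear bound in general.

For $S\subseteq\mathbb R^d$, let $\operatorname{conv}_{\mathcal F}S$ be the intersection of all members of $\mathcal F$ that contain $S$, or $\mathbb R^d$ if there are none.

**Theorem C.** *Let $\mathbb F=\mathbb Z_2$, let $b\ge0$ be an integer, and put $h=4^{d+4}(b+1)$. Let $\mathcal F$ be a family of subsets of $\mathbb R^d$.*

1. *Suppose that $\mathcal F$ is finite, $\bigcap\mathcal F=\emptyset$, and $\beta_j(\bigcap\mathcal G)\le b$ for all $\mathcal G\subsetneq\mathcal F$ and $j<\lceil d/2\rceil$. Then some subfamily with fewer than $h$ members has empty intersection.*
2. *Suppose that $\beta_j(\operatorname{conv}_{\mathcal F}S)\le b$ for all finite $S$ and $j<\lceil d/2\rceil$. Then every set of $h$ points has disjoint nonempty subsets $S,S'$ with $\operatorname{conv}_{\mathcal F}S\cap\operatorname{conv}_{\mathcal F}S'\ne\emptyset$.*

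Linear growth in $b$ is optimal: consider the $(b+1)$-element subsets of a set of $b+2$ points.

### 1.3. Continuous maps

Holmsen and Hubard [HH, §1.3] asked whether the fractional Helly theorem and the second selection lemma [ABFK] extend to continuous maps. Gromov [Gr] had proved the selection statement for complete complexes. Holmsen and Hubard proved it for random complexes and for a class of tame piecewise linear maps. Both questions have positive answers.

**Theorem D.** *Let $n\ge d+1$ and $0<\alpha\le1$.*

1. *Consider $n$ convex sets in $\mathbb R^M$ such that at least $\alpha\binom n{d+1}$ of their $(d+1)$-tuples intersect. Every continuous map from $\mathbb R^M$ to a space of dimension at most $d$ has a fibre that meets at least $(1-(1-\alpha)^{1/(d+1)})n$ of the sets.*
2. *There are constants $c_d,C_d>0$, depending only on $d$, with the following property. Let $K$ be a complex with $n$ vertices and at least $\alpha\binom n{d+1}$ faces of dimension $d$. For every continuous map $|K|\to\mathbb R^d$, some point lies in the images of at least $c_d\alpha^{C_d}n^{d+1}$ of these faces.*

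The constant in part 1 is optimal, since it is already optimal for the identity map of $\mathbb R^d$.

Section 2 proves Theorems A and D(1). Sections 3, 4 and 5 prove Theorems B, C and D(2). The four sections are independent.

## 2. A counting inequality

Put $m=d+1$. Let $V_1,\dots,V_m$ be disjoint nonempty finite index sets with $|V_i|=n_i$. For each $v\in\bigcup_iV_i$, let $A_v$ be a subset of a topological space $X$. For $J\subseteq[m]$, define
$$T_J=\prod_{i\notin J}V_i,\qquad A_t=\bigcap_{i\notin J}A_{t_i}\quad(t\in T_J).$$
The set $T_{[m]}$ consists of the empty tuple, for which $A_t=X$. Let $N$ be the number of tuples $t\in T_\emptyset$ with $A_t\ne\emptyset$.

**Theorem 2.1.** *Let $f\colon X\to Y$ be continuous, where $Y$ has dimension at most $d$. Let $1\le s_i\le n_i$ be integers such that no point of $Y$ lies in more than $s_i$ of the sets $f(A_v)$, $v\in V_i$. Then*
$$N\le\prod_{i=1}^m n_i-\prod_{i=1}^m(n_i-s_i)+\sum_{\emptyset\ne J\subseteq[m]}\Big(\prod_{i\in J}s_i\Big)\sum_{t\in T_J}\beta_{|J|-1}(A_t).\tag{1}$$

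If (1) fails, a dimension count produces a compatible sequence of chains, which we call a ladder, with nonzero weight. The dimension of $Y$ then forces that weight to be zero.

The algebra is that of a Koszul complex of generic linear forms, and the vanishing argument is modelled on Castelnuovo–Mumford regularity. Counting faces with generic linear forms goes back to Stanley [St] and Kalai [K1]. Colourful bounds without Betti terms were proved for $d$-collapsible complexes in [BGT], and for $d$-Leray complexes by McGinnis [Mc].

### 2.1. Ladders

We may assume that the Betti numbers in (1) are finite. Extending the field does not change them, so we may also assume that $\mathbb F$ is infinite.

Let $U_i=\mathbb F^{s_i}$. Choose vectors $u_v\in U_i$, $v\in V_i$, such that any $s_i$ of them form a basis; Vandermonde vectors will do. Put $U_J=\bigotimes_{i\in J}U_i$, with $U_\emptyset=\mathbb F$. For $0\le r\le m$ and $p\ge0$, define
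$$E^r_p=\bigoplus_{|J|=r}\ \bigoplus_{t\in T_J}C_p(A_t)\otimes U_J,$$
where $C_p$ denotes singular chains. All other $E^r_p$ are zero.

The singular boundary gives maps $\partial\colon E^r_p\to E^r_{p-1}$. Define $\delta\colon E^r_p\to E^{r+1}_p$ on the summand $(J,t)$ by
$$\delta(c\otimes w)=\sum_{i\notin J}(-1)^{|\{j\in J:\,j<i\}|}\;c\otimes(w\otimes u_{t_i}).$$
Here $u_{t_i}$ is inserted in the tensor position indexed by $i$. The $i$th term lies in the summand $(J\cup\{i\},t')$, where $t'$ is $t$ with its $i$th coordinate deleted. This makes sense because $A_t\subseteq A_{t'}$. We have $\delta^2=0$ and $\partial\delta=\delta\partial$.

A *ladder* is a sequence $z_r\in E^r_r$, $0\le r\le m$, such that
$$\delta z_{r-1}=\partial z_r\qquad(1\le r\le m).\tag{2}$$
Its *weight* is the vector $\lambda\in\mathbb F^{T_\emptyset}$ whose entry $\lambda_t$ is the sum of the coefficients of the $t$-component of $z_0$.

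**Lemma 2.2.** *If (1) fails, there is a ladder of nonzero weight.*

*Proof.* Let $G_i$ be the kernel of the surjection $\mathbb F^{V_i}\to U_i$ that sends the basis vector $v$ to $u_v$. Identify $\mathbb F^{T_\emptyset}$ with $\bigotimes_i\mathbb F^{V_i}$. Let $\Lambda_0$ consist of the vectors in $G_1\otimes\dots\otimes G_m$ that are supported on the $N$ intersecting tuples. Then
$$\dim\Lambda_0\ge N+\prod_i(n_i-s_i)-\prod_i n_i.$$
Choose a point $x_t\in A_t$ for each intersecting tuple. For $\lambda\in\Lambda_0$, let $z_0(\lambda)$ have $t$-component $\lambda_tx_t$.

We construct subspaces $\Lambda_0\supseteq\Lambda_1\supseteq\dots\supseteq\Lambda_m$ and linear maps $z_r\colon\Lambda_r\to E^r_r$ satisfying (2). Suppose this has been done up to $r-1$, and let $\lambda\in\Lambda_{r-1}$. Every component of $\delta z_{r-1}(\lambda)$ is a reduced $(r-1)$-cycle:

- If $r=1$, the component $(\{i\},t')$ has coefficient sum $\sum_{v\in V_i}\lambda_{(t',v)}u_v$. This vanishes because $\lambda\in G_1\otimes\dots\otimes G_m$.
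- If $r\ge2$, then $\partial\delta z_{r-1}=\delta\partial z_{r-1}=\delta^2z_{r-2}=0$.

Taking homology classes therefore gives a linear map
$$\Lambda_{r-1}\longrightarrow\bigoplus_{|J|=r}\ \bigoplus_{t\in T_J}\widetilde H_{r-1}(A_t)\otimes U_J.$$
Let $\Lambda_r$ be its kernel. Choose solutions $z_r$ of (2) on a basis of $\Lambda_r$ and extend linearly.

The dimension lost in step $r$ is at most the sum of the terms of (1) with $|J|=r$. Thus $\Lambda_m\ne0$ if (1) fails. Every $\lambda\in\Lambda_m$ is the weight of a ladder. ∎

**Lemma 2.3.** *Suppose that $X$ is a finite simplicial complex of dimension at most $d$ and that the $A_v$ are subcomplexes. Suppose that, for each $i$, every nonempty simplex lies in at most $s_i$ of the $A_v$ with $v\in V_i$. Then every ladder has weight zero.*

*Proof.* Form the total complex $\mathrm{Tot}$, in which $E^r_p$ has degree $p-r$ and the differential on $E^r_p$ is $\delta+(-1)^r\partial$. We claim that $H_0(\mathrm{Tot})=0$.

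Order the vertices of $X$. The resulting inclusion of simplicial chains into singular chains commutes with $\delta$ and is a homology isomorphism on every $A_t$. There are finitely many values of $r$, so it induces a homology isomorphism of total complexes. We may therefore prove the claim with simplicial chains.

For fixed $p$, the complex $(E^\bullet_p,\delta)$ is then a direct sum over the $p$-simplices $\sigma$ of $X$. Put $V_i(\sigma)=\{v\in V_i:\sigma\in A_v\}$. The summand of $\sigma$ is the tensor product of the $m$ two-term complexes
$$\mathbb F^{V_i(\sigma)}\longrightarrow U_i,\qquad v\longmapsto u_v,$$
each placed in degrees $0$ and $1$.

Each of these maps is injective, because $|V_i(\sigma)|\le s_i$. By the Künneth formula, $(E^\bullet_p,\delta)$ has cohomology only at $r=m$. Filtering by $p$, we find that $\mathrm{Tot}$ has homology only in degrees $p-m$ with $p\le d$. All these degrees are negative, which proves the claim.

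Now let $(z_r)$ be a ladder. By (2), the sum $z_0\pm z_1\pm\dots\pm z_m$ with suitable signs is a $0$-cycle of $\mathrm{Tot}$, and hence a boundary. Its component with $r=0$ gives $z_0\in\partial E^0_1$. So every component of $z_0$ has coefficient sum zero. ∎

### 2.2. Proof of Theorem 2.1

Suppose that (1) fails, and take a ladder of weight $\lambda\ne0$. It involves finitely many singular simplices. Let $Q\subseteq Y$ be the union of their images under $f$. Let $B_v\subseteq Q$ be the union of the $f$-images of those simplices that occur in a summand $(J,t)$ with $v$ a coordinate of $t$.

These sets are compact, and $B_v\subseteq f(A_v)$. Applying $f$ to all chains gives a ladder of weight $\lambda$ for the subsets $B_v$ of $Q$.

For $y\in Q$, put
$$W_y=Q\setminus\bigcup\{B_v:y\notin B_v\}.$$
The distinct sets $W_y$ form a finite open cover of $Q$. Choose a finite open refinement $\mathcal O$ in which every point lies in at most $d+1$ members. Its nerve $\Sigma$ has dimension at most $d$. A partition of unity subordinate to $\mathcal O$ gives a continuous map $g\colon Q\to|\Sigma|$.

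Let $P_v$ be the subcomplex of $\Sigma$ induced on the members of $\mathcal O$ that meet $B_v$. Then $g(B_v)\subseteq|P_v|$. Applying $g$ therefore gives a ladder of weight $\lambda$ for the subcomplexes $P_v$ of $\Sigma$.

Each member of $\mathcal O$ lies in some $W_y$, and so meets only sets $B_v$ that contain $y$. Hence each vertex of $\Sigma$, and thus each nonempty simplex, lies in at most $s_i$ of the $P_v$ with $v\in V_i$. Lemma 2.3 gives $\lambda=0$, a contradiction. ∎

### 2.3. Proofs of Theorems A and D(1)

Assume $\alpha>0$, and let each $V_i$ index a copy of the given family. For every $j\le m$, at least an $\alpha$-fraction of the $j$-element subfamilies intersect, since a random $j$-subset of a random $m$-subset is uniform. Hence $N\ge\alpha n^m$.

Let $s$ be the largest number of images $f(A)$, over members $A$ of the family, that have a common point. Put $s_i=s$ and $x=s/n$.

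For Theorem A, take $X=Y$ and $f=\mathrm{id}$. If $|J|=r$, then $A_t$ is an intersection of $j=d+1-r$ members, and $r-1=d-j$. So every Betti number in (1) is at most $b$. Dividing by $n^m$ gives
$$\alpha\le1-(1-x)^m+b\big((1+x)^m-1\big)\le(b+1)(e^{mx}-1).$$
Consequently
$$mx\ge\ln\Big(1+\frac{\alpha}{b+1}\Big)\ge\frac{\alpha}{2(b+1)},$$
which is Theorem A.

For Theorem D(1), take $X=\mathbb R^M$ and let $f$ be the given map. Every $A_t$ is convex or empty, so all Betti numbers in (1) vanish. Thus $\alpha\le1-(1-x)^{d+1}$, as required. ∎

## 3. The abstract conjecture is false

We write $K[W]$ for the subcomplex induced on $W$. The building block is Gale's alternating moment curve [Ga].

**Lemma 3.1.** *For every $a\ge1$ there is a complex $L_a$ on $3a$ vertices such that:*

- *every set of at most $a$ vertices is a face;*
- *every face has at most $2a$ vertices;*
- *every induced subcomplex on a nonempty vertex set is contractible or homotopy equivalent to a sphere.*

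*Proof.* Identify $\mathbb R^a$ with the space of real polynomials of degree less than $a$. Let $L_a$ be the nerve of the open half-spaces
$$H_i=\{p:(-1)^ip(i)>0\},\qquad 1\le i\le3a.$$
Any $a$ of them intersect, by interpolation.

A set $S\subseteq[3a]$ consists of at most $3a-|S|+1$ runs of consecutive integers. It therefore contains at least $2|S|-3a-1$ pairs $\{i,i+1\}$. If $S$ is a face, a polynomial witnessing this has a root in each corresponding interval $(i,i+1)$. Hence $2|S|-3a-1\le a-1$, so $|S|\le2a$.

By the nerve theorem, $L_a[W]$ is homotopy equivalent to $\bigcup_{i\in W}H_i$. This is the complement of a closed convex cone $\Gamma\ne\mathbb R^a$. If $\Gamma$ is a linear subspace, its complement is homotopy equivalent to a sphere. Otherwise choose $z\in\Gamma$ with $-z\notin\Gamma$. If $(1-t)y-tz\in\Gamma$ for some $0\le t<1$, then $y\in\Gamma$. So the complement of $\Gamma$ is star-shaped about $-z$. ∎

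For complexes $K$ and $L$ on vertex sets $V$ and $U$, define the lexicographic product $K\circ L$ on $V\times U$ as follows. A set $S$ is a face if its projection $\pi(S)\subseteq V$ is a face of $K$ and every fibre $S_v=\{u:(v,u)\in S\}$ is a face of $L$.

**Lemma 3.2.** *Let $K'=K\circ L_a$, and let $W$ be a nonempty set of vertices of $K'$.*

1. *If $|W|\le a$, then $K'[W]$ is homotopy equivalent to $K[\pi(W)]$.*
2. *The total Betti number of $K'[W]$ is at most $3^{|V|}$, whatever $a$ is.*

*Proof.* (1) Every fibre of $W$ is a face of $L_a$. Thus $K'[W]$ consists of all $S\subseteq W$ with $\pi(S)\in K$. Any section $\iota\colon\pi(W)\to W$ is a simplicial map. We have $\pi\iota=\mathrm{id}$, and $\iota\pi$ is homotopic to the identity because $S\cup\iota\pi(S)$ is a face whenever $S$ is.

(2) Filter the unreduced simplicial chain complex of $K'[W]$ by $|\pi(S)|$. The associated graded complex is a direct sum over the nonempty faces $\sigma$ of $K[\pi(W)]$. Up to a degree shift, the summand of $\sigma$ is isomorphic to
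$$\bigotimes_{v\in\sigma}C_*(L_a[W_v]).$$
By Lemma 3.1 its homology has dimension at most $2^{|\sigma|}$. Finally, $\sum_{\sigma\subseteq V}2^{|\sigma|}=3^{|V|}$. ∎

*Proof of Theorem B.* Let $K_0$ be a single vertex. Given $K_i$, choose $a\ge q$ with $\Psi(a)\ge3^{|V(K_i)|}$, and put $K_{i+1}=K_i\circ L_a$.

Property 1 passes from $K_i$ to $K_{i+1}$. For vertex sets of size at most $a$, use Lemma 3.2(1) and the monotonicity of $\Psi$. For larger vertex sets, use Lemma 3.2(2) and the choice of $a$.

Property 2 is preserved because $a\ge q$. Each step multiplies the number of vertices by $3a$ and the maximum size of a face by at most $2a$. So a face of $K_i$ contains at most a fraction $(2/3)^i$ of the vertices. Take $i\ge1$ with $(2/3)^i\le\varepsilon$. ∎

## 4. Linear Helly and Radon bounds

In this section all chains have coefficients in $\mathbb Z_2$. A chain map from the simplicial chains of a complex to the singular chains of a space is *nontrivial* if it sends each vertex to a sum of an odd number of points. We use the following result from [GPPTW], which is also stated in [ABG].

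**Homological van Kampen–Flores theorem.** *For every nontrivial chain map $g$ from $\Delta_{d+2}^{(\lceil d/2\rceil)}$ to $\mathbb R^d$, there are disjoint faces $\sigma,\tau$ such that the supports of $g(\sigma)$ and $g(\tau)$ intersect.*

As in [Ma], [T] and [GPPTW], we construct a map with control over where each face goes. The new step replaces Ramsey's theorem. We cone to one random element $x$, and then use a leave-one-out argument to show that $x$ was never needed.

**Proposition 4.1.** *Let $L$ be a complex of dimension $k\ge1$ with $\ell$ nonempty faces, and let $P$ be a finite set with $|P|>4\ell^2(b+1)$. Assign to each nonempty $S\subseteq P$ a nonempty subset $X(S)$ of a space $X$. Suppose that $X(S)\subseteq X(S')$ whenever $S\subseteq S'$, and that $\beta_j(X(S))\le b$ for $j<k$.*

*Then there are a nontrivial chain map $g$ from $L$ to $X$ and nonempty sets $S_\sigma\subseteq P$ such that $g(\sigma)$ is supported in $X(S_\sigma)$, and $S_\sigma\cap S_\tau=\emptyset$ whenever $\sigma\cap\tau=\emptyset$.*

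*Proof.* Write $S+x$ for $S\cup\{x\}$, and write $H_j(S)$ for the unreduced homology of $X(S)$. Thus $\dim H_j(S)\le b+1$ for $j<k$. All maps between these groups are induced by inclusions.

We need one fact from linear algebra. Let $(W_y)$ be a finite family of subspaces of a vector space of dimension at most $b+1$. Call $y$ *exceptional* if $W_y\not\subseteq\sum_{y'\ne y}W_{y'}$. At most $b+1$ indices are exceptional. Indeed, some subfamily of at most $b+1$ subspaces spans $\sum_yW_y$, and it must include every exceptional index.

**Step 1: choosing the sets.** Put $a=2\ell(b+1)$. Choose, uniformly at random, an element $x\in P$ together with pairwise disjoint $a$-element sets $R_\sigma,R'_\sigma\subseteq P\setminus\{x\}$, two for each nonempty face $\sigma$. This is possible because $|P|\ge2\ell a+1$. Define
$$S^-_\sigma=\bigcup_{\emptyset\ne\rho\subsetneq\sigma}(R_\rho\cup R'_\rho),\qquad S^0_\sigma=S^-_\sigma\cup R_\sigma,\qquad S_\sigma=S^0_\sigma\cup R'_\sigma.$$
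Disjoint faces receive disjoint sets $S_\sigma$, and $S_\rho\subseteq S^-_\sigma$ for $\rho\subsetneq\sigma$.

We require two conditions for each face $\sigma$, where $j=\dim\sigma$.

- **(K)** If $j\ge1$, every class in $H_{j-1}(S^-_\sigma)$ that vanishes in $H_{j-1}(S^-_\sigma+x)$ also vanishes in $H_{j-1}(S^0_\sigma)$.
- **(I)** If $j<k$, the image of $H_j(S^0_\sigma+x)$ in $H_j(S_\sigma+x)$ is contained in the image of $H_j(S_\sigma)$.

For (K), condition on the two sets $S^-_\sigma$ and $R_\sigma+x$. Then $x$ is uniform in the latter set. For $y\in R_\sigma+x$, put
$$W_y=\ker\big(H_{j-1}(S^-_\sigma)\to H_{j-1}(S^-_\sigma+y)\big).$$
For $y\ne x$, this subspace maps to zero in $H_{j-1}(S^0_\sigma)$. So (K) holds unless $x$ is exceptional, which has probability at most $(b+1)/(a+1)$.

For (I), condition on $S^0_\sigma$ and $R'_\sigma+x$. This fixes the set $S_\sigma+x$, and $x$ is uniform in $R'_\sigma+x$. For $y\in R'_\sigma+x$, put
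$$W_y=\operatorname{im}\big(H_j(S^0_\sigma+y)\to H_j(S_\sigma+x)\big).$$
For $y\ne x$, this subspace lies in the image of $H_j(S_\sigma)$. So (I) also fails with probability at most $(b+1)/(a+1)$.

The total probability of failure is at most $2\ell(b+1)/(a+1)<1$. Fix a choice that satisfies all the conditions.

**Step 2: building the chain map.** Choose a point $p\in X(\{x\})$. By induction on $j=\dim\sigma$, we construct a $j$-chain $g(\sigma)$ in $X(S_\sigma)$. If $j<k$, we also construct a $(j+1)$-chain $\eta(\sigma)$ in $X(S_\sigma+x)$. They will satisfy
$$\partial g(\sigma)=g(\partial\sigma),\qquad\partial\eta(\sigma)=g(\sigma)+c(\sigma),\tag{3}$$
where $c(\sigma)=p$ for $j=0$, and $c(\sigma)=\eta(\partial\sigma)$ for $j\ge1$.

Let $j=0$. By (I), the point $p$ is homologous in $X(S_\sigma+x)$ to a $0$-chain $g(\sigma)$ in $X(S_\sigma)$. This chain has an odd number of points. A chain witnessing the homology serves as $\eta(\sigma)$.

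Let $j\ge1$. The chain $c(\sigma)$ lies in $X(S^-_\sigma+x)$, and
$$\partial c(\sigma)=g(\partial\sigma)+c(\partial\sigma)=g(\partial\sigma).$$
Here $c(\partial\sigma)=p+p=0$ if $j=1$, and $c(\partial\sigma)=\eta(\partial\partial\sigma)=0$ if $j>1$.

Thus $g(\partial\sigma)$ is a cycle in $X(S^-_\sigma)$ that bounds in $X(S^-_\sigma+x)$. By (K), it equals $\partial g'$ for a chain $g'$ in $X(S^0_\sigma)$. If $j=k$, put $g(\sigma)=g'$.

If $j<k$, consider the cycle $c(\sigma)+g'$ in $X(S^0_\sigma+x)$. By (I), we can write
$$c(\sigma)+g'=z+\partial\eta(\sigma),$$
where $z$ is a cycle in $X(S_\sigma)$ and $\eta(\sigma)$ is a chain in $X(S_\sigma+x)$. Put $g(\sigma)=g'+z$. Then (3) holds, and the induction is complete. ∎

*Proof of Theorem C.* Take $L=\Delta_{d+2}^{(\lceil d/2\rceil)}$. Then $\ell<2^{d+3}$, so $h>4\ell^2(b+1)$. Suppose that $|P|\ge h$ and that sets $X(S)\subseteq\mathbb R^d$ satisfy the hypotheses of Proposition 4.1. By the homological van Kampen–Flores theorem, there are disjoint nonempty $S,S'\subseteq P$ with $X(S)\cap X(S')\ne\emptyset$.

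For part 2, apply this with $X(S)=\operatorname{conv}_{\mathcal F}S$.

For part 1, let $(F_i)_{i\in P}$ be a minimal subfamily with empty intersection. Put $X(S)=\bigcap_{i\in P\setminus S}F_i$, with $X(P)=\mathbb R^d$. By minimality, $X(S)$ is nonempty whenever $S$ is. For disjoint $S$ and $S'$ we have $X(S)\cap X(S')=\bigcap_{i\in P}F_i=\emptyset$. Hence $|P|<h$. ∎

## 5. The second selection lemma for continuous maps

We use the following theorem.

**Gromov's overlap theorem [Gr].** *There is $\kappa=\kappa(d)\in(0,1]$ such that, for all sufficiently large $M$ and every continuous map $|\Delta_M^{(d)}|\to\mathbb R^d$, some point lies in the images of at least a $\kappa$-fraction of the $d$-faces.*

To prove Theorem D(2), we map the barycentric subdivision of $\Delta_M^{(d)}$ into $K$ so that most of it is spread evenly. The method is dependent random choice [FS], which has been used to find homeomorphs in dense complexes [LNY].

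Let $V$ be the vertex set of $K$, and let $E\subseteq V^{d+1}$ be the set of ordered $d$-faces. Put $\gamma=|E|/n^{d+1}$. Then $\gamma\ge\alpha\,(d+1)!/(d+1)^{d+1}$. A *flag* of a $j$-face $\sigma$ is a chain $\sigma_0\subset\dots\subset\sigma_j=\sigma$ with $\dim\sigma_i=i$.

**A random simplicial map.** Choose $w=(w_0,\dots,w_d)\in E$ uniformly. Label the nonempty faces of $\Delta_M^{(d)}$ in order of increasing dimension. For a $j$-face $\sigma$, choose its label $x_\sigma$ uniformly, using fresh randomness, from
$$D_\sigma=\{v\in V:(x_{\sigma_0},\dots,x_{\sigma_{j-1}},v,w_{j+1},\dots,w_d)\in E\text{ for every flag of }\sigma\}.$$
This set contains $w_j$. For $j=0$ this holds because $w\in E$, and for $j\ge1$ it holds because $x_{\sigma_{j-1}}\in D_{\sigma_{j-1}}$.

Every flag of a $d$-face is labelled by an element of $E$. The labels therefore define a simplicial map $\varphi$ from the barycentric subdivision of $\Delta_M^{(d)}$ to $K$.

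**Most choices are made from large sets.** Put $\theta=2^{-d-2}\kappa\gamma$. Define $\varepsilon_0,\dots,\varepsilon_d$ recursively by
$$\varepsilon_j=\theta\prod_{\emptyset\ne\rho\subsetneq\sigma}\varepsilon_{\dim\rho},$$
where $\sigma$ is any $j$-face. Each $\varepsilon_j$ is a power of $\theta$ whose exponent depends only on $j$. Call a $j$-face $\sigma$ *thin* if $|D_\sigma|<\varepsilon_jn$. Call a $d$-face *good* if none of its nonempty faces, including itself, is thin.

Consider the event that a given $j$-face $\sigma$ is thin but none of its proper faces is. It is determined by $w$ and the labels of the $r=2^{j+1}-2$ nonempty proper faces $\rho$ of $\sigma$. Each outcome of these variables that lies in the event has probability at most
$$\frac1{\gamma n^{d+1}}\prod_\rho\frac1{\varepsilon_{\dim\rho}\,n}.$$
The set $D_\sigma$ is a function of these labels and of $w_{j+1},\dots,w_d$, and it must contain $w_j$. So the event contains at most $\varepsilon_jn^{d+1+r}$ outcomes of positive probability. Its probability is therefore at most $\theta/\gamma=2^{-d-2}\kappa$.

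By a union bound, a given $d$-face fails to be good with probability at most $\kappa/2$. Fix a value of $w$ for which this bound holds conditionally. The choice is independent of the face and of $M$.

**Even spreading.** Fix $e\in E$ and a $d$-face $\tau$, and expose the labels one dimension at a time. A $j$-face that is not thin receives any prescribed label with conditional probability at most $1/(\varepsilon_jn)$. Hence the probability that $\tau$ is good and has a flag labelled $e$ is at most
$$\mu=\frac{(d+1)!}{\varepsilon_0\cdots\varepsilon_d\,n^{d+1}}.$$

With $w$ fixed, the labellings of the subfaces of different $d$-faces have the same distribution, and they are independent for disjoint $d$-faces. As $M\to\infty$, almost all pairs of $d$-faces are disjoint. By Chebyshev's inequality, for large $M$ there is thus an outcome with both of the following properties:

- At most a $2\kappa/3$-fraction of the $d$-faces are not good.
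- For each $e\in E$, at most a $2\mu$-fraction of the $d$-faces are good and have a flag labelled $e$.

**Conclusion.** Let $f\colon|K|\to\mathbb R^d$ be continuous. Apply Gromov's theorem to $f\circ\varphi$. It gives a point $y$ such that at least a $\kappa/3$-fraction of the $d$-faces of $\Delta_M^{(d)}$ are good and have $y$ in their image.

Each of these faces has a flag labelled by an ordered face of $K$ whose $f$-image contains $y$. So there are at least $\kappa/(6\mu)$ such ordered faces. The number of $d$-faces of $K$ whose images contain $y$ is therefore at least
$$\frac{\kappa\,\varepsilon_0\cdots\varepsilon_d}{6\,((d+1)!)^2}\,n^{d+1}\ge c_d\,\alpha^{C_d}\,n^{d+1}.$$
This proves Theorem D(2). ∎

## 6. Remaining questions

We leave three questions open.

1. Does the hypothesis of Theorem A imply a $(p,q)$-theorem? The method of [AKMM] needs a fractional Helly theorem for the family of *all* intersections, which that hypothesis does not supply.
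2. Can a bounded $\Psi$ be used in Theorem B? Our construction needs $\Psi$ to be unbounded.
3. Can the factor $4^{d+4}$ in Theorem C be replaced by a polynomial in $d$?
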